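\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\S}{\mathbb S}
\newcommand{\PP}{\mathcal P}
\newcommand{\KK}{\mathcal K}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\NN}{\mathcal N}
\newcommand{\EE}{\mathbf E}
\newcommand{\ee}{\mathbf e}
\newcommand{\RR}{\mathbf R}
\newcommand{\qq}{\mathfrak q}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\lp}{\preccurlyeq}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\numberwithin{equation}{section}

\title{Traveling hopfions for the easy-plane Landau--Lifshitz equation}
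\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the three-dimensional Landau--Lifshitz equation with easy-plane anisotropy has smooth finite energy traveling waves of any prescribed Hopf invariant, at every sufficiently small speed. We also construct traveling waves whose far field is not axisymmetric, which disproves a conjecture of de Laire. Both results are obtained by desingularizing closed braids made of vortex lines of opposite polarities.
\end{abstract}

\section{Introduction}

The magnetization $m(t,x)\in\S^2$ of an easy-plane ferromagnet filling $\R^3$ evolves by the Landau--Lifshitz equation
\[
\partial_tm+m\times(\Delta m-m_3e_3)=0 .
\]
Its Hamiltonian is
\[
E(m)=\int_{\R^3}e(m),\qquad e(m)=\tfrac12\big(|\nabla m|^2+m_3^2\big).
\]
A traveling wave is a solution $u(x_1-ct,x_2,x_3)$. Its profile solves
\begin{equation}\label{TW}
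\Res(u):=-\Delta u-(|\nabla u|^2+u_3^2)u+u_3e_3-c\,u\times\partial_1u=0.\tag{TW$_c$}
\end{equation}

Papanicolaou and Spathis \cite{PS} computed a branch of axisymmetric solutions for $0<c<1$. For small $c$ these are vortex rings, and Lin and Wei \cite{LW} proved that such rings exist. De Laire \cite{dL} studied general finite energy solutions that are uniformly continuous. For $0<c<1$ he showed that they are smooth, that the nonconstant ones have energy bounded away from zero, and that they converge at infinity to a point of the equator. We normalize this point to be $e_1$. Recently Juneman, Li and Wei \cite{JLW} obtained weak solutions at every speed in $(0,1)$. In dimension three their solutions can have arbitrarily small energy, and then they are not uniformly continuous.

\subsection{Traveling waves in every homotopy class}

Since it has a limit at infinity, a uniformly continuous subsonic wave is a map $\S^3\to\S^2$. Its homotopy class is given by the Hopf invariant $H(u)\in\Z$, the linking number of the preimages of two regular values. Solitons with $H\neq0$ are called hopfions. In ferromagnets they were proposed by Dzyaloshinskii and Ivanov \cite{DI}, and moving ones have been found numerically in the isotropic and easy-axis cases \cite{Co,Su,BR}.

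Those computations use maps that are equivariant under simultaneous rotations of $\R^3$ and $\S^2$. This reduction is of no use in the easy-plane case. The continuous symmetry of the target moves the value at infinity, so an equivariant finite energy wave is invariant. It then factors through a half-plane, and $H(u)=0$. An easy-plane hopfion therefore has no continuous symmetry, and to our knowledge none had been constructed. Our main result gives them in every class.

\begin{teo}\label{thm-hopf}
Let $Q\in\Z$ and $L\geq1$. There is $c_0>0$ such that, for every $c\in(0,c_0)$, equation \eqref{TW} has at least $L$ geometrically distinct smooth, Lipschitz, finite energy solutions that tend to $e_1$ at infinity and satisfy
\[
H(u)=Q .
\]
Their energy is $(12\pi^2+o(1))|\log c|^2/c$ as $c\to0$.
\end{teo}

Here two waves are geometrically distinct if they are not related by an isometry of $\R^3$ and an isometry of $\S^2$ preserving the equator. The threshold $c_0$ depends on $Q$ and $L$. We make no claim about stability.

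\subsection{Comparison with the Gross--Pitaevskii equation}

Our waves consist of nearly parallel vortex lines. A model for such lines was derived by Klein, Majda and Damodaran \cite{KMD}. Its relation to the Ginzburg--Landau energy is studied in \cite{dPK,CJ}, and its analogue for coaxial Gross--Pitaevskii rings in \cite{JS}. We refer to \cite{dPJMW} for recent work on filament dynamics. D\'avila, del Pino, Medina and Rodiac \cite{DDMR1,DDMR2} constructed exact Ginzburg--Landau and Gross--Pitaevskii solutions with interacting helical lines. These include helices wound around a straight line of opposite circulation, a configuration that we use as a building block. Their solutions have infinite energy, as do the Landau--Lifshitz helices of \cite{WYang}. Finite energy Gross--Pitaevskii waves with several coaxial rings are constructed in \cite{AHLW}. In each of these constructions of steady solutions, a screw or axial symmetry reduces the problem to two variables.

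The Landau--Lifshitz equation has one more degree of freedom. A vortex line has a circulation $\pm2\pi$, and also a polarity, the value $u_3=\pm1$ on the line. The direction in which a ring travels depends on the product of the two signs. Rings of opposite circulations can therefore travel together if their polarities are opposite. They may be linked, which produces the Hopf invariant. They may also be tilted with respect to each other, which affects the far field.

\subsection{Sketch of the proof of Theorem~\ref{thm-hopf}}

Fix signs $d_1,\dots,d_n\in\{\pm1\}$ and two permutations $\sigma,\iota$ of $\{1,\dots,n\}$ that preserve them, with $\iota^2=1$ and $\iota\sigma\iota=\sigma^{-1}$. Let $\PP$ be the space of $\gamma\in L^2_{\rm loc}(\R;\C^n)$ with $\gamma_j(t+2\pi)=\gamma_{\sigma(j)}(t)$. We identify $\C$ with $\R^2$ and use the scalar product $\langle\gamma,\zeta\rangle=\sum_j\int_0^{2\pi}\gamma_j\cdot\zeta_j\,dt$, with norm $\|\cdot\|$. We call $\gamma$ \emph{symmetric} if $\gamma_{\iota(j)}(-t)=\overline{\gamma_j(t)}$.

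Given a large radius $R$, set
\begin{equation}\label{par}
\Lambda=\log R,\qquad c=\frac{\Lambda}{2R},\qquad \delta=\Big(\frac2\Lambda\Big)^{1/2}.
\end{equation}
Every small $c>0$ is of this form. Let $e_r=(0,\sin t,\cos t)$ and $e_t=e_r'$, so that $(e_r,e_1,e_t)$ is a direct frame. To $\gamma$ we associate the arcs
\begin{equation}\label{X}
X_j(t)=R\big[(1+\delta\Re\gamma_j(t))\,e_r+\delta\Im\gamma_j(t)\,e_1\big].
\end{equation}
If the $\gamma_j$ never meet, these arcs form a closed braid $\Gamma=\Gamma_+\cup\Gamma_-$, where $\Gamma_\pm$ contains the strands with $d_j=\pm1$. We give the $j$th strand circulation $2\pi d_j$ and polarity $d_j$. To leading order, the braid travels at speed $c$ if
\begin{equation}\label{K}
\KK_j(\gamma):=\gamma_j''+\Re\gamma_j+\sum_{l\neq j}d_jd_l\frac{\gamma_j-\gamma_l}{|\gamma_j-\gamma_l|^2}=0,\qquad j=1,\dots,n .
\end{equation}
A \emph{balanced braid} is a symmetric solution $\gamma^0\in\PP$ of \eqref{K} without collisions. The function $\ee=(\cos t,\dots,\cos t)$ solves the linearized system; it corresponds to translation along $e_3$. We call $\gamma^0$ \emph{nondegenerate} if every symmetric solution in $\PP$ of the linearized system is a multiple of $\ee$. The linking number of $\Gamma_+$ and $\Gamma_-$ is
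\[
\Lk(\gamma)=\frac1{2\pi}\sum_{d_j=1,\ d_l=-1}\int_0^{2\pi}d\arg(\gamma_j-\gamma_l).
\]

\begin{teo}\label{thm-glue}
Let $\gamma^0$ be a nondegenerate balanced braid. For every small $c>0$, equation \eqref{TW} has a smooth Lipschitz solution $u$, tending to $e_1$ at infinity, such that the pair $(\{u_3=1\},\{u_3=-1\})$ is isotopic to $(\Gamma_+,\Gamma_-)$ and
\[
H(u)=\Lk(\gamma^0),\qquad E(u)=(n\pi^2+o(1))\frac{|\log c|^2}{c}.
\]
\end{teo}

Without a continuous symmetry, each bending mode of the lines gives a small eigenvalue of the linearized equation, and the number of such modes grows with $R$. We treat them in three ranges of the frequency in $t$.
\begin{itemize}
\item Up to $\Lambda^7$, we move the curves themselves, by solving a regularized Biot--Savart equation in a space of analytic functions (Section~\ref{sec-BS}).
\item Between $\Lambda^7$ and $R$, we move them by a diffeomorphism of $\R^3$, which is one of the unknowns.
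\item Above $R$, an additive correction is enough.
\end{itemize}
In these variables the linear and nonlinear estimates lose only powers of $\log R$ (Section~\ref{sec-lin}). The simplest approximate solution, whose error is a negative power of $R$ (Section~\ref{sec-app}), is then accurate enough. The proof is completed in Section~\ref{sec-red}.

It remains to find the braids. Five strands twisted $k$ fifths of a turn around a strand of the opposite sign form a rope with linking number $k$. We can control such a rope when $|k|$ is large. To reach every $Q$ we place side by side two ropes with twists $k$ and $Q-k$. The following is proved in Section~\ref{sec-ode}.

\begin{prop}\label{prop-braid}
\begin{enumerate}
\item[(i)] Let $Q\in\Z$. For infinitely many $k\geq1$ there is a nondegenerate balanced braid with twelve strands and $\Lk=Q$. It consists of two mutually unlinked ropes, namely the torus links $T(5,k)$ and $T(5,Q-k)$, each with a core of the opposite sign.
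\item[(ii)] There is a nondegenerate balanced braid with four strands such that $\sum d_j=0$ and the two numbers
\[
\mathcal T_1=\sum_jd_j\int_0^{2\pi}\Re\gamma^0_j\,dt,\qquad \mathcal T_2=\sum_jd_j\int_0^{2\pi}\Im\gamma^0_j\,\sin t\,dt
\]
are nonzero.
\end{enumerate}
\end{prop}

Theorem~\ref{thm-hopf} follows from Theorem~\ref{thm-glue} and part (i), applied with $L$ different values $k>|Q|$. The waves are geometrically distinct because the absolute values of the linking numbers between the components of $\{u_3=1\}$ and those of $\{u_3=-1\}$ add up to $2k-Q$.

\subsection{The far field}

Let $u$ be a uniformly continuous finite energy solution with $0<c<1$ and limit $e_1$. Outside a ball, $u_1+iu_2$ has a phase that tends to zero. Extend this phase to a smooth function $\theta_u$ on $\R^3$ and put $G=u_1\nabla u_2-u_2\nabla u_1-\nabla\theta_u$. By \cite[Theorem 1.6]{dL}, as $|x|\to\infty$ in the direction $\hat x\in\S^2$,
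\[
|x|^2(u_1+iu_2-1)\longrightarrow i\,\frac{\alpha\hat x_1+\beta_2\hat x_2+\beta_3\hat x_3}{(1-c^2+c^2\hat x_1^2)^{3/2}},
\]
where
\begin{equation}\label{ab}
\alpha=\frac1{4\pi}\Big(2c\int e(u)u_3-(1-c^2)\int G_1\Big),\qquad \beta_j=-\frac{1-c^2}{4\pi}\int G_j .
\end{equation}
The corresponding expansion for the Gross--Pitaevskii equation is due to Gravejat \cite{Gr}, and Wei and Yao \cite{WYao} proved that there the coefficients $\beta_j$ always vanish. De Laire conjectured that they also vanish for \eqref{TW}, so that every wave would be asymptotically axisymmetric \cite[Remark 1.7]{dL}. This is false.

\begin{teo}\label{thm-far}
For every small $c>0$, equation \eqref{TW} has a smooth, Lipschitz, finite energy solution with $\beta_2\neq0$. For these solutions, $\beta_2/\alpha$ has a nonzero limit as $c\to0$.
\end{teo}

The reason for the difference can be described informally. The momentum is proportional to the sum of the vector areas of $\Gamma_+$ and $\Gamma_-$, and rotation invariance makes it parallel to the velocity. The far field sees the difference of the two areas, on which there is no such constraint. The proof is in Section~\ref{sec-far}.

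\paragraph{Notations.}
In Sections~\ref{sec-BS}--\ref{sec-red} and~\ref{sec-far}, the braid $\gamma^0$ is fixed and $R$ is large. Besides \eqref{par} we use
\[
\rho=R\Lambda^{-6},\qquad K=\Lambda^7 .
\]
We write $A\lesssim B$ or $A=O(B)$ if $|A|\leq CB$. We write $A\lp B$ or $A=O_*(B)$ if $|A|\leq\Lambda^CB$. In both cases $C$ is independent of $R$. We denote by $\PP_{\leq a}$ the finite dimensional space of elements of $\PP$ whose Fourier series contain only frequencies $|\nu|\leq a$. We fix a smooth function $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1/2]$ and to $0$ on $[3/4,\infty)$.

\section{Estimates for the Biot--Savart field}\label{sec-BS}

We use the planar vortex of Hang and Lin \cite{HL} (see also \cite{LW}). In polar coordinates it is the smooth map $U_0=(e^{i\vartheta}\sin\Theta(r),\cos\Theta(r))$, where
\begin{equation}\label{profile}
\Theta''+r^{-1}\Theta'+(1-r^{-2})\sin\Theta\cos\Theta=0,\qquad\Theta(0)=0,\qquad\Theta'>0,
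\end{equation}
and $\pi/2-\Theta$ and its derivatives are $O(e^{-r/2})$. Outside the Appendix we replace $\Theta$ by $\pi/2-\chi(r/\Lambda^2)(\pi/2-\Theta)$, which equals $\pi/2$ for $r\geq\Lambda^2$. The resulting errors are smaller than any power of $1/R$, and we do not display them.

Call a smooth symmetric $\gamma\in\PP$ \emph{admissible} if $\|\gamma-\gamma^0\|_{C^2}\leq\varepsilon_0$ and $\|\gamma'''\|_\infty\leq\Lambda^9$, where $\varepsilon_0$ is small and fixed. Let $r=\operatorname{dist}(x,\Gamma)$. Denote by $s$, $T$ and $\kappa$ the arclength, the unit tangent and the curvature vector of $\Gamma$. Let $N_1$ be the unit vector along $e_r-(e_r\cdot T)T$, and let $N_2=T\times N_1$.

The strands are at distance $\gtrsim R\delta$ from each other and $|\kappa|\lesssim1/R$. Hence the tube $\{r<\rho\}$ has coordinates
\[
x=X_j(t)+y,\qquad y=y_1N_1+y_2N_2,\qquad y_1+iy_2=re^{i\vartheta}.
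\]
In the variables $(y,s)$ the metric is Euclidean up to $O(r/R)$, and the frame has derivative $O(1/R)$. In the tube we write $d=d_j$. The field
\[
B(x)=\sum_l\frac{d_l}2\int_0^{2\pi}\frac{X_l'\times(x-X_l)}{|x-X_l|^3}\,dt
\]
is divergence free and curl free outside $\Gamma$, and its periods lie in $2\pi\Z$.

\begin{lemma}\label{lem-B}
We have $|B|\lesssim1/r$, and $|B|\lesssim R^2|x|^{-3}$ for $|x|\geq4R$. In the tube,
\[
B=d\,\frac{T\times y}{r^2}+\tilde B,\qquad|\tilde B|\lesssim\frac{\Lambda+|\log r|}R .
\]
\end{lemma}

\begin{proof}
The first bound holds because the length of $\Gamma$ in a ball is at most a constant times the radius. The second holds because the curves are closed. In the tube put $Y=X/R$ and $\epsilon=r/R$. Then
\begin{equation}\label{RB}
RB=\sum_l\frac{d_l}2\int_{-\pi}^{\pi}\frac{Y_l'(t+\tau)\times D_l}{(D_l\cdot D_l)^{3/2}}\,d\tau,\qquad D_l=Y_j(t)+\frac yR-Y_l(t+\tau).
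\end{equation}
The terms with $l\neq j$ are $O(1/\delta)$. Let $\lambda=(Y_j'\cdot Y_j')^{1/2}=1+O(\delta)$. Since $y\cdot Y_j'=0$,
\begin{equation}\label{den}
D_j\cdot D_j=(\epsilon^2+\lambda^2\tau^2)\big(1+O(|\tau|+\epsilon)\big),\qquad D_j\cdot D_j\gtrsim\epsilon^2+\tau^2 .
\end{equation}
The numerator for $l=j$ is $Y_j'\times y/R+O(\epsilon|\tau|+\tau^2)$. So the integrand is
\[
\frac{Y_j'\times y/R}{(\epsilon^2+\lambda^2\tau^2)^{3/2}}+O\big((\epsilon^2+\tau^2)^{-1/2}\big),
\]
and its integral is $2R\,T\times y/r^2+O(|\log\epsilon|)$.
\end{proof}

We define the force on the $j$th strand by an integral over the normal plane,
\begin{equation}\label{force}
f=\Big(\pi\int_0^\infty\Theta'^2r\,dr\Big)\kappa+\int_{\R^2}\frac{\Theta'\sin\Theta}r\,\big(2d\cos\Theta\,\tilde B+c\,e_1\big)\times T\,dy,
\end{equation}
and we normalize it as
\[
\FF_j(\gamma)=\frac{\delta}{2\pi}|X_j'|\,(f\cdot N_1,f\cdot N_2).
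\]
Lemma~\ref{lem-err} will show that this is the component of the error along the translation modes.

Let $\mathcal A^i$ be the complexification of the space of symmetric elements of $\PP$ whose real components extend holomorphically to the strip $|\Im t|<1/K$ with $i$ bounded derivatives. We give it the corresponding supremum norm. Scalar products are extended bilinearly. The solution $\gamma^0$ is analytic in a fixed strip.

Let $S$ be the Fourier multiplier $\chi(|\nu|/\Lambda^9)$. It is a convolution with a kernel bounded in $L^1$, and Fourier coefficients of elements of $\mathcal A^0$ decay like $e^{-|\nu|/K}$. Therefore
\begin{equation}\label{smooth}
\|Sv\|_{\mathcal A^2}+\Lambda^{-9}\|Sv\|_{\mathcal A^3}+R\,\|v-Sv\|_{C^2(\R)}\lesssim\|v\|_{\mathcal A^2}.
\end{equation}

\begin{lemma}\label{lem-F}
On a ball of $\mathcal A^2$ whose radius is independent of $R$, the map $v\mapsto(\FF-\KK)(\gamma^0+Sv)$ extends holomorphically with values in $\mathcal A^0$, and its norm is $O(\delta\log\Lambda)$.
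\end{lemma}

\begin{proof}
We use \eqref{RB} with $t$ and $v$ complex, $\tau,y_1,y_2$ real, and $r\leq\Lambda^2$. The lower bounds for $D_l\cdot D_l$ in \eqref{den} and below hold for the real parts, so the integrands are holomorphic.

Let $l\neq j$. Let $g=g_1e_r+g_2e_1$, where $(g_1,g_2)=\gamma_j(t)-\gamma_l(t)$. Then $g\cdot g$ stays close to a compact subset of $(0,\infty)$. Dropping $y$ costs $O_*(1/R)$, and for $y=0$ formula \eqref{X} gives
\[
D_l\cdot D_l=4\sin^2(\tau/2)(1+O(\delta))+\delta^2\big(g\cdot g+O(|\tau|)\big)\gtrsim\tau^2+\delta^2 .
\]
The numerator is $\delta\,e_t\times g+O(\tau^2+\delta^2)$. Thus the integrand equals
\[
\frac{\delta\,e_t\times g}{(\tau^2+\delta^2g\cdot g)^{3/2}}+O\big((\tau^2+\delta^2)^{-1/2}\big),
\]
and the $l$th term of \eqref{RB} is $d_l\,e_t\times g/(\delta\,g\cdot g)+O(\log\Lambda)$.

Let $l=j$. For $|\tau|\geq\Lambda^{-9}$ the integrand is $O(1/|\tau|)$, which contributes $O(\log\Lambda)$. For $|\tau|\leq\Lambda^{-9}$ the numerator is
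\[
Y_j'\times y/R+\tfrac12\tau^2\,Y_j'\times Y_j''+O(\epsilon|\tau|+\Lambda^9|\tau|^3).
\]
This remainder and the one in \eqref{den} contribute $O(1)$. Integrating the two main terms, we find
\[
R\tilde B=\frac d2\log\Big(\frac Rr\Big)\,T\times R\kappa+\frac1\delta\sum_{l\neq j}d_l\frac{e_t\times g}{g\cdot g}+O(\log\Lambda).
\]
Both $\Theta'\sin\Theta/r$ and $2\Theta'\sin\Theta\cos\Theta/r$ have integral $2\pi$ over $\R^2$. Hence
\[
Rf=\pi\Lambda\,(R\kappa+e_1\times T)+\frac{2\pi}\delta\sum_{l\neq j}d_jd_l\frac g{g\cdot g}+O(\log\Lambda).
\]
Write $\gamma_j=(a,b)$. Up to $O(\delta^2)$, the components of $R\kappa$ along $(N_1,N_2)$ are $(-1+\delta(a''+a),\,\delta b'')$, and those of $e_1\times T$ are $(1,0)$. Since $\Lambda\delta^2=2$, the lemma follows.
\end{proof}

We can now find curves whose force is prescribed and essentially has no high frequencies.

\begin{prop}\label{prop-curve}
For each symmetric $h\in\PP_{\leq K}$ with $\|h\|\leq R^{-1/2}$, there are an admissible $\gamma^h$ and a number $\mu\in\R$ such that
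\begin{equation}\label{Fh}
\|\FF(\gamma^h)-h-\mu\ee\|_\infty\lesssim R^{-1}.
\end{equation}
As $R\to\infty$, $\gamma^h\to\gamma^0$ in $C^2$ uniformly in $h$. For fixed $R$, the map $h\mapsto\gamma^h$ is continuous into every $C^i$.
\end{prop}

\begin{proof}
The operator $D\KK(\gamma^0)$ is self-adjoint, and its symmetric kernel is $\R\ee$. So for $g\in\mathcal A^0$ there is a unique pair $(v,\mu)$ with $D\KK(\gamma^0)v=g+\mu\ee$, $v$ symmetric and $v\perp\ee$. The differential equation continues $v$ to the strip, and Gronwall's lemma gives $\|v\|_{\mathcal A^2}\lesssim\|g\|_{\mathcal A^0}$. We use this inverse to write
\[
\KK(\gamma^0+v)+(\FF-\KK)(\gamma^0+Sv)=h+\mu\ee,\qquad v\perp\ee,
\]
as a fixed point problem. By Lemma~\ref{lem-F} and Cauchy's estimates, the second term and its Lipschitz constant are $o(1)$ on a fixed ball. Also $\|h\|_{\mathcal A^0}=o(1)$. The contraction principle gives a solution $v=o(1)$, real on $\R$ and continuous in $h$. Put $\gamma^h=\gamma^0+Sv$. Then \eqref{Fh} follows from \eqref{smooth}.
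\end{proof}

\section{Properties of the approximate solution}\label{sec-app}

Let $\gamma$ be admissible. Define $e^{i\theta}$ outside $\Gamma$ by $\nabla\theta=B$ and $e^{i\theta}\to1$ at infinity. Set
\[
U=\big(e^{i\theta}\sin\Theta(r),\ d\cos\Theta(r)\big),
\]
so that $U=(e^{i\theta},0)$ for $r\geq\Lambda^2$. In the tube,
\begin{equation}\label{rot}
U=\RR(x)U_0(y),\qquad|\nabla\RR|\lesssim\frac{\Lambda+|\log r|}R,\qquad|(\nabla\RR)U_0|\lesssim\frac\Lambda R .
\end{equation}
Here $\RR$ is $\operatorname{diag}(1,d,d)$ followed by the rotation about $e_3$ through the angle $\theta-d\vartheta$. The bounds come from Lemma~\ref{lem-B}.

Let $w=(1+r)^{-1}$, and let $\mathcal H$ be the Hilbert space of fields $\varphi\perp U$ with
\[
\|\varphi\|_{\mathcal H}^2=\int_{\R^3}|\nabla\varphi|^2+\varphi_3^2+w^2|\varphi|^2<\infty .
\]
Compactly supported fields are dense in $\mathcal H$, and $\mathcal H\subset L^6$. To $\zeta\in\PP$ we associate the vector field
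\[
\xi=\xi[\zeta]=\chi(r/\rho)\,\big(\Re\zeta_j(t)\,N_1+\Im\zeta_j(t)\,N_2\big).
\]

\begin{lemma}\label{lem-err}
We have $|\nabla U|+|U_3|\lesssim w$ and $\|\nabla^2U\|_{L^4(B(x,1))}\lesssim w(x)$. Moreover,
\begin{gather}
\|\Res(U)\|_{L^4}+\|\Res(U)\|_{\mathcal H^*}\lp R^{-1/2},\label{err1}\\
\int\Res(U)\cdot(\xi[\zeta]\cdot\nabla)U=\frac{2\pi}\delta\langle\FF(\gamma),\zeta\rangle+O_*(R^{-1}\|\zeta\|).\label{err2}
\end{gather}
\end{lemma}

\begin{proof}
The first bound follows from Lemma~\ref{lem-B}. Let $e_\Theta=(e^{i\theta}\cos\Theta,-d\sin\Theta)$ and $e_\theta=(ie^{i\theta},0)$. Since $\div B=0$,
\begin{align*}
\Res(U)\cdot e_\Theta&=-\Delta\Theta+\sin\Theta\cos\Theta\,(|B|^2-1)+cd\sin\Theta\,B_1,\\
\sin\Theta\,\Res(U)\cdot e_\theta&=-\nabla(\sin^2\Theta)\cdot B+cd\,\partial_1\cos\Theta .
\end{align*}
For $r\geq\Lambda^2$ this gives $\Res(U)=-cB_1e_3$. For $r\leq\Lambda^2$ put $\omega=y/r$, $\omega^\perp=T\times\omega$ and $\mathbf v=2d\cos\Theta\,\tilde B+ce_1$. Using \eqref{profile} and $\Delta r=1/r-\kappa\cdot\omega+O(r/R^2)$, we get
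\begin{equation}\label{res}
\Res(U)\cdot e_\Theta=\Theta'\,\kappa\cdot\omega+\frac{\sin\Theta}r\,\mathbf v\cdot\omega^\perp+O_*(R^{-2}),\qquad\Res(U)\cdot e_\theta=-d\,\Theta'\,\mathbf v\cdot\omega .
\end{equation}
Thus $|\Res(U)|\lesssim R^{-1}(\Lambda+\log_+(1/r))\,w$ on $\R^3\setminus\Gamma$. As $U$ is Lipschitz and $\Gamma$ has codimension two, $\Delta U$ has no singular part. The bound on $\nabla^2U$ follows from local elliptic estimates.

The pointwise bound gives the $L^4$ part of \eqref{err1}, and also the dual estimate on $\{r\leq\Lambda^2\}$. On $\{r\geq\Lambda^2\}$ we pair $cB_1$ with $\varphi_3$ and use $\int_{r>1}|B|^2\lesssim R\Lambda$.

The integrand in \eqref{err2} vanishes for $r\geq\Lambda^2$. For $r\leq\Lambda^2$, the field $\xi$ is constant on each normal disc, and \eqref{res} shows that the integrand equals
\[
\Theta'^2(\kappa\cdot\omega)(\xi\cdot\omega)+\frac{\Theta'\sin\Theta}r\big[(\xi\cdot\omega)(\mathbf v\cdot\omega^\perp)-(\xi\cdot\omega^\perp)(\mathbf v\cdot\omega)\big]+O_*(R^{-2}|\xi|).
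\]
The bracket is $\xi\cdot(\mathbf v\times T)$. By \eqref{force}, the integral over the disc is $f\cdot\xi+O_*(R^{-2}|\xi|)$. Since $dx=(1+O(r/R))\,dy\,ds$, integration in $s$ gives \eqref{err2}.
\end{proof}

\section{The projected problem}\label{sec-lin}

Let $\EE=\PP_{\leq R}\times\mathcal H$. For $z=(\zeta,\varphi)\in\EE$ set
\[
|\zeta|_*^2=R^{-1}\big(\|\zeta'\|^2+\Lambda^{12}\|\zeta\|^2\big),\qquad\|z\|_\EE^2=|\zeta|_*^2+\|\varphi\|_{\mathcal H}^2,\qquad\|z\|_X=\|z\|_\EE+\|\nabla^2\varphi\|_{L^4}.
\]
Put $g_\zeta=|\xi|/\rho+|\nabla\xi|+|\nabla^2\xi|$. The Bernstein inequalities $\|\zeta'\|\leq R\|\zeta\|$ and $\|\zeta\|_\infty\lesssim R^{1/2}\|\zeta\|$, together with the Sobolev inequalities, give
\begin{equation}\label{basic}
\|g_\zeta\|_\infty\lesssim|\zeta|_*,\qquad\|wg_\zeta\|_{L^2}\lesssim\Lambda^{1/2}|\zeta|_*,\qquad\|\varphi\|_{W^{1,\infty}}\lesssim\|z\|_X .
\end{equation}
For small $\|z\|_X$ we define
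\begin{equation}\label{ansatz}
u_z=V\circ\Phi^{-1},\qquad\Phi=\operatorname{id}+\xi[\zeta],\qquad V=\frac W{|W|},\qquad W=U+\varphi .
\end{equation}
Let $J=\det D\Phi$, $\mathsf A=J\,D\Phi^{-1}D\Phi^{-T}$ and $\mathsf b=J\,D\Phi^{-1}e_1$. Then $\div\mathsf b=0$ and
\begin{equation}\label{Epull}
E(u_z)=\frac12\int\mathsf A\nabla V:\nabla V+JV_3^2 .
\end{equation}
For a test direction $\dot z=(\dot\zeta,\dot\varphi)\in\EE$, let $\dot V=(\dot\varphi-(V\cdot\dot\varphi)V)/|W|$, $\dot\xi=\xi[\dot\zeta]$ and $\dot u=\dot V-DV\,D\Phi^{-1}\dot\xi$. We set
\begin{equation}\label{G}
\GG(z)[\dot z]=\int J\,(\Res(u_z)\circ\Phi)\cdot\dot u=\frac d{d\varepsilon}\Big|_{\varepsilon=0}E(u_{z+\varepsilon\dot z})-c\int\dot u\cdot\big(V\times(\mathsf b\cdot\nabla)V\big),
\end{equation}
first for bounded compactly supported $\dot\varphi$ and then by density. We have $\GG(z)[(0,\dot\varphi)]=\int F(z)\cdot\dot\varphi$, where $F(z)$ is the projection of $J|W|^{-1}\Res(u_z)\circ\Phi$ on $U^\perp$.

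\begin{lemma}\label{lem-nl}
On a ball for $\|\cdot\|_X$ whose radius is independent of $R$, the maps $z\mapsto\GG(z)\in\EE^*$ and $z\mapsto F(z)\in L^4$ are $C^2$, with first and second derivatives $\lp1$. The bilinear form $D\GG(0)$ is bounded on $\EE\times\EE$, and the last term of \eqref{G} contributes $O(\Lambda^{-4}\|z\|_\EE\|\dot z\|_\EE)$ to it.
\end{lemma}

\begin{proof}
Let $P,P'$ denote entries of $(\nabla W,W_3)$. Let $\dot P$ denote an entry of $(\nabla\dot\varphi,\dot\varphi_3)$, and $\dot M$ an entry of $(\dot\varphi,\nabla\dot\xi,c\dot\xi)$. We claim that $\GG(z)[\dot z]$ is a sum of integrals of terms
\begin{equation}\label{struct}
a(W,\nabla\xi)\,P\dot P\qquad\text{and}\qquad a(W,\nabla\xi)\,PP'\dot M,
\end{equation}
with smooth coefficients $a$. This is clear from \eqref{Epull} and \eqref{G}, except for the term
\[
c\,|W|^{-3}\det\big(W,(\mathsf b\cdot\nabla)W,\dot\varphi\big).
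\]
Expand this determinant along the third components. Two of the three terms have the form \eqref{struct}. The one containing $(\mathsf b\cdot\nabla)W_3$ takes that form after an integration by parts, because $\div\mathsf b=0$.

A derivative in a direction $z^i$ either replaces a factor $P$ by one bounded by $n^i=|\nabla\varphi^i|+|\varphi_3^i|$, or produces a factor bounded by $m^i=|\varphi^i|+g_{\zeta^i}$. We have $|P|\lesssim w+n$, where $n$ refers to the base point $z$. By \eqref{basic},
\[
\|n^i\|_{L^2\cap L^\infty}+\|wm^i\|_{L^2}+\|m^i\|_\infty\lp\|z^i\|_X .
\]
For the test direction, $\|\dot P\|_{L^2}+\|w\dot M\|_{L^2}\lp\|\dot z\|_\EE$, and $\dot M$ is controlled in $L^6$ or in $L^\infty$. Consider a derivative of \eqref{struct} of order at least one. Each resulting term is a product of bounded factors with one of the following: two of these $L^2$ quantities, or $\dot M$ and two factors in $L^2\cap L^\infty$. H\"older's inequality gives the bounds for $\GG$.

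At $z=0$ the first derivative contains only products of two $L^2$ quantities, so it is $O(\Lambda\|z\|_\EE\|\dot z\|_\EE)$. In the last term of \eqref{G} we gain the factor $c$, or we use $c|\dot\xi|\leq\Lambda^{-5}g_{\dot\zeta}$. This proves the last assertion.

Finally, $F(z)$ is a sum of terms $a(U,W,\nabla W,\nabla\xi,\nabla^2\xi)P$ and $a(U,W,\nabla\xi)\nabla^2W$. The derivatives of the first kind of term are bounded in $L^2\cap L^\infty$ as above. For the second kind we also use
\begin{equation}\label{D2U}
\|\psi\nabla^2U\|_{L^4}\lesssim\|w(|\psi|+|\nabla\psi|)\|_{L^4},
\end{equation}
which follows from Lemma~\ref{lem-err} and Morrey's inequality on unit balls.
\end{proof}

Let $\chi_0$ be the multiple of $\chi(r)$ for which $\int\chi_0\,\partial_iU_0\cdot\partial_lU_0\,dy=\delta_{il}$. Put $Z_i=\RR\,\partial_iU_0$. Define $p(\varphi)\in\PP$ by integrating over normal discs:
\[
p(\varphi)=\Big(\int\chi_0\,\varphi\cdot Z_1\,dy,\ \int\chi_0\,\varphi\cdot Z_2\,dy\Big).
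\]
We introduce the subspaces
\[
\EE_1=\{z\in\EE:\zeta\perp\PP_{\leq K}\},\qquad\EE_0=\{z\in\EE_1:p(\varphi)\perp\PP_{\leq R}\}.
\]

\begin{prop}\label{prop-coer}
For $z\in\EE_0$ we have $D\GG(0)[z,z]\gtrsim\Lambda^{-3}\|z\|_\EE^2$.
\end{prop}

\begin{proof}
\emph{Step 1: reduction to a straight tube.}
By Lemma~\ref{lem-nl} it is enough to bound the second derivative of \eqref{Epull} along $\varepsilon z$. Its density is
\begin{equation}\label{dens}
\qq_U(\varphi)+2\mathsf A'\nabla U:\nabla\varphi+2J'U_3\varphi_3+\tfrac12\mathsf A''\nabla U:\nabla U+\tfrac12J''U_3^2,
\end{equation}
where $\mathsf A',J'$ are linear and $\mathsf A'',J''$ are quadratic in $\nabla\xi$, and
\[
\qq_U(\varphi)=|\nabla\varphi|^2+\varphi_3^2-(|\nabla U|^2+U_3^2)|\varphi|^2 .
\]
For $r>1$ put $\psi=\varphi\cdot e_\theta/\sin\Theta$. For $r>\rho$, the density \eqref{dens} equals $|\nabla\psi|^2+|\nabla\varphi_3|^2+(1-|B|^2)\varphi_3^2$.

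In the tube write $\varphi=\RR\tilde\varphi$ and $\tilde\xi=(\chi(r/\rho)\zeta,0)$. Replace $(U,\varphi,\xi)$ in \eqref{dens} by $(U_0,\tilde\varphi,\tilde\xi)$, and the metric by $dy^2+ds^2$. We estimate the change.
\begin{itemize}
\item The metric changes by $O(\Lambda^{-6})$, and $\nabla\xi$ changes by $O(\Lambda^{-6}g_\zeta)$.
\item By \eqref{rot}, $|(\nabla\RR)U_0|\lesssim\Lambda^{-5}w$, and $|\nabla\RR|\lesssim\Lambda^{-5}w$ for $r\geq1$.
\item For $r\leq1$, the Sobolev inequality on discs gives $\|(\nabla\RR)\tilde\varphi\|_{L^2}\lp R^{-1}\|\varphi\|_{\mathcal H}$.
\end{itemize}
By \eqref{basic}, the integral therefore changes by $O(\Lambda^{-4}\|z\|_\EE^2)$. At a negligible cost we also replace $U_0$ by the untruncated vortex, keeping the components of $\tilde\varphi$ in the frame $(e_\Theta,e_\theta)$.

The integral over the straight periodic tubes is exactly $\int\qq_{U_0}(\phi)\,dy\,ds$, where
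\[
\phi=\tilde\varphi-(\tilde\xi\cdot\nabla)U_0 .
\]
To see this, take $\tilde\varphi$ smooth. The path \eqref{ansatz} built from $(U_0,\varepsilon\tilde\varphi,\varepsilon\tilde\xi)$ and the path $(U_0+\varepsilon\phi)/|U_0+\varepsilon\phi|$ agree near $r=\rho$ and have the same velocity at $\varepsilon=0$. Since $U_0$ is a critical point, the energy has the same second derivative along both. The general case follows by density.

\emph{Step 2: a lower bound.}
On each disc decompose $\phi$ as in Lemma~\ref{lem-2D}. Its coefficient along the translations is $b=p(\varphi)-\zeta$. Let $p_0$ be its coefficient along $e_3\times U_0$, and put
\[
I=\int[\phi^\perp]_\rho^2\,ds+\int_{r<\rho}|\partial_s\phi|^2\,dy\,ds+\int_{r>\rho}|\nabla\psi|^2+|\nabla\varphi_3|^2+\varphi_3^2 .
\]
The frequencies of $\zeta$ lie in $(K,R]$, and those of $p(\varphi)$ are above $R$. Hence
\begin{equation}\label{freq}
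|\zeta|_*^2+R\|p(\varphi)\|^2+\Lambda^2\rho^{-2}\int|b|^2\,ds\lesssim R^{-1}\|b'\|^2\lesssim I .
\end{equation}
So the negative term $\rho^{-2}|b|^2$ of Lemma~\ref{lem-2D} can be absorbed. The term containing $p_0$ is negligible, since $\int p_0^2\,ds\lesssim\|\varphi\|_{\mathcal H}^2$. We obtain
\[
D\GG(0)[z,z]\geq C^{-1}I-C\Lambda^{-4}\|z\|_\EE^2 .
\]
It remains to show that $\|\varphi\|_{\mathcal H}^2\lesssim\Lambda^3I$.

\emph{Step 3: control of the phase.}
We have
\[
\tilde\varphi-p_0\,e_3\times U_0=\phi^\perp+p(\varphi)\cdot\nabla U_0-(1-\chi(r/\rho))\,\zeta\cdot\nabla U_0 .
\]
Since $[(1-\chi(r/\rho))\partial_iU_0]_\rho\lesssim1/\rho$, estimate \eqref{freq} gives
\begin{equation}\label{part}
\int[\tilde\varphi-p_0\,e_3\times U_0]_\rho^2\,ds\lesssim I,\qquad\int_{r<\rho}|\partial_s\tilde\varphi|^2\lesssim I+\Lambda|\zeta|_*^2\lesssim\Lambda I .
\end{equation}
The field $p_0\,e_3\times U_0$ adds to $\psi$ a constant on each disc. Therefore $\int_{r>1}|\nabla\psi|^2\lesssim\Lambda I$. Extend $\psi$ to $r<1$, using on each disc the same extension operator from $\{1<r<2\}$, bounded in $L^2$ and $H^1$ and preserving constants. Then $\psi\in L^6$ and $\int_{\R^3}|\nabla\psi|^2\lesssim\Lambda I$.

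We now use the Hardy inequality
\begin{equation}\label{hardy}
\int_{\R^3}w^2\psi^2\lesssim\Lambda^2\int_{\R^3}|\nabla\psi|^2 .
\end{equation}
On $\{r\geq R\}$ this is the classical one. On $\{r\leq R\}$ we have $w^2\lesssim\Omega$, where
\[
\Omega(x)=\int_\Gamma(1+|x-X|)^{-3}\mathbf 1_{|x-X|\leq3R}\,ds .
\]
The Newtonian potential $v$ of $\Omega$ satisfies $0<v\lesssim\Lambda\int_\Gamma(1+|x-X|)^{-1}ds\lesssim\Lambda^2$. The inequality $\int(-\Delta v/v)\psi^2\leq\int|\nabla\psi|^2$ then gives \eqref{hardy}.

Thus $\int w^2\psi^2\lesssim\Lambda^3I$. On $\{1<r<2\}$ this and \eqref{part} give $\int p_0^2\,ds\lesssim\Lambda^3I$. Together with \eqref{part} and the definition of $I$, these bounds control every term of $\|\varphi\|_{\mathcal H}^2$ by $\Lambda^3I$.
\end{proof}

\begin{prop}\label{prop-proj}
Let $\gamma=\gamma^h$. There is a unique $z\in\EE_0$ with $\|z\|_X\leq R^{-1/4}$ such that $\GG(z)$ vanishes on $\EE_0$. It satisfies $\|z\|_X\lp R^{-1/2}$.
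\end{prop}

\begin{proof}
Consider forms $\ell\in\EE_1^*$ such that $\ell(0,\dot\varphi)=\int F\cdot\dot\varphi$ with $F\in L^4$ and $F\perp U$. Put $\|\ell\|_Y=\|\ell\|_{\EE_1^*}+\|F\|_{L^4}$. By Proposition~\ref{prop-coer} and the Lax--Milgram lemma, there is a unique $z=\mathsf T\ell\in\EE_0$ with $D\GG(0)z=\ell$ on $\EE_0$, and $\|z\|_\EE\lp\|\ell\|_Y$. We show that $\|z\|_X\lp\|\ell\|_Y$.

There is a multiplier $\lambda\in\PP_{\leq R}$ such that
\[
D\GG(0)[z,(0,\dot\varphi)]-\ell(0,\dot\varphi)=\langle\lambda,p(\dot\varphi)\rangle,\qquad\dot\varphi\in\mathcal H .
\]
Take $\dot\varphi=\chi(r/2)(\Re\lambda\,Z_1+\Im\lambda\,Z_2)$. Then $p(\dot\varphi)=\lambda$ and $\|\dot\varphi\|_{\mathcal H}\lesssim R^{1/2}\|\lambda\|$, so $\|\lambda\|\lp R^{1/2}\|\ell\|_Y$. The multiplier term has a density $O(|\lambda|/R)$ supported in $\{r<1\}$. By Bernstein's inequality, this density is $\lp\|\ell\|_Y$ in $L^2\cap L^\infty$. The terms that involve $\xi$ are bounded in $L^4$ by Lemma~\ref{lem-nl}.

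The equation gives the tangential part of $\Delta\varphi$, and the normal part is $U\cdot\Delta\varphi=-2\nabla U:\nabla\varphi-\Delta U\cdot\varphi$. Hence
\[
|\Delta\varphi|\lesssim|\nabla\varphi|+|\varphi_3|+(w+|\Delta U|)|\varphi|+F_1,\qquad\|F_1\|_{L^4}\lp\|\ell\|_Y .
\]
Apply the local $W^{2,2}$ estimate, and then the local $W^{2,4}$ estimate, to $\varphi$ minus its mean on $B(x,3)$. This gives
\[
\|\nabla^2\varphi\|_{L^4(B(x,1))}\lesssim\|F_1\|_{L^4(B(x,3))}+\big\||\nabla\varphi|+|\varphi_3|+w|\varphi|\big\|_{L^2(B(x,3))}.
\]
Summing fourth powers over a covering proves that $\|\mathsf T\ell\|_X\lp\|\ell\|_Y$.

The functions $h$ and $\ee$ belong to $\PP_{\leq K}$, and $\|\dot\zeta\|\leq R^{1/2}|\dot\zeta|_*$. Thus \eqref{Fh}, \eqref{err1} and \eqref{err2} give $\|\GG(0)\|_Y\lp R^{-1/2}$. By Lemma~\ref{lem-nl}, the map $z\mapsto-\mathsf T(\GG(z)-D\GG(0)z)$ is a contraction of the ball of radius $R^{-1/4}$, and its fixed point has the stated size.
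\end{proof}

\section{Construction of the traveling waves}\label{sec-red}

\begin{proof}[Proof of Theorem~\ref{thm-glue}]
\emph{Step 1: the low frequencies.}
Let $z^h$ be given by Proposition~\ref{prop-proj}. Define $\Psi(h)\in\PP_{\leq K}$ by
\[
\GG(z^h)[(\dot\zeta,0)]=-\frac{2\pi}\delta\langle\Psi(h),\dot\zeta\rangle,\qquad\dot\zeta\in\PP_{\leq K}.
\]
For these $\dot\zeta$ we have $|\dot\zeta|_*\lp R^{-1/2}\|\dot\zeta\|$. By Lemma~\ref{lem-nl}, \eqref{err2} and \eqref{Fh},
\begin{equation}\label{Psi}
\|\Psi(h)-h-\mu\ee\|\lp R^{-1}.
\end{equation}

Equation \eqref{TW} is invariant under
\[
u(x)\mapsto\operatorname{diag}(1,-1,1)\,u(-x_1,-x_2,x_3).
\]
Since $\gamma^h$ is symmetric, the half-turn maps $\Gamma$ to itself and reverses its orientation. Hence $U$ is invariant. The induced action on $\EE$ preserves $\EE_0$ and $\GG$, and on the component $\zeta$ it is the reflection whose fixed points are the symmetric elements. By uniqueness $z^h$ is invariant, so $\Psi(h)$ is symmetric.

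The map $\Psi$ is continuous. Indeed, let $h_i\to h$ with $R$ fixed. The corresponding maps $U$ and $\varphi$ are bounded in $W^{2,4}_{\rm loc}$, so along a subsequence they converge in $C^1_{\rm loc}$, and the functions $\zeta$ converge too. The limit satisfies the equation, the constraints and the bound of Proposition~\ref{prop-proj}, so it is $z^h$. Finally, $\Psi$ is an integral over a bounded set that involves only first derivatives.

Let $\Pi$ be the orthogonal projection on $\ee^\perp$. By \eqref{Psi}, the map $h\mapsto h-\Pi\Psi(h)$ sends the set of symmetric $h\in\PP_{\leq K}\cap\ee^\perp$ with $\|h\|\leq R^{-1/2}$ into itself. Brouwer's theorem gives $h$ with $\Psi(h)\in\R\ee$. Fix this $h$, and write $z=z^h$ and $u=u_z$. There are $\lambda\in\PP_{\leq R}$ and $\mu'\in\R$ such that
\begin{equation}\label{mult}
\GG(z)[(\dot\zeta,\dot\varphi)]=\langle\lambda,p(\dot\varphi)\rangle-\mu'\langle\ee,\dot\zeta\rangle\qquad\text{for all }(\dot\zeta,\dot\varphi)\in\EE .
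\end{equation}

\emph{Step 2: the multipliers vanish.}
By \eqref{mult}, $\Res(u)\circ\Phi$ is supported in $\{r<1\}$. The map $\dot\varphi\mapsto\dot V$ is a pointwise isomorphism from $U^\perp$ to $V^\perp$, close to the identity. For a vector field $\eta$, let $\varphi_\eta$ be the preimage of $DV\,D\Phi^{-1}\eta$. On $\{r<1\}$, by \eqref{rot} and \eqref{basic},
\[
\varphi_\eta=(\eta\cdot N_1)Z_1+(\eta\cdot N_2)Z_2+o(1)|\eta| .
\]
The direction $(\dot\zeta,\varphi_{\dot\xi})$ has $\dot u=0$, so $\GG(z)$ vanishes on it. Hence
\[
\mu'\langle\ee,\dot\zeta\rangle=\langle\lambda,p(\varphi_{\dot\xi})\rangle=\langle\lambda,\dot\zeta\rangle+o(1)\|\lambda\|\|\dot\zeta\|\qquad\text{for all }\dot\zeta\in\PP_{\leq R}.
\]
It follows that $\|\lambda-\mu'\ee\|=o(1)|\mu'|$.

On the other hand,
\[
\Res(u)\cdot\partial_3u=\div\big(e(u)e_3-\partial_3u\cdot\nabla u\big)-c\,u\cdot(\partial_1u\times\partial_3u).
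\]
The field under the divergence is integrable. The last term is a multiple of a component of the pull-back of the area form, which is an integrable divergence free field and so has integral zero. Thus $\int\Res(u)\cdot\partial_3u=0$, that is, $\langle\lambda,p(\varphi_{e_3})\rangle=0$. Since $e_3\cdot e_r=\cos t$, we have $p(\varphi_{e_3})=\ee+o(1)$. Therefore $\mu'=0$ and $\lambda=0$.

So $u$ solves \eqref{TW}. It is Lipschitz and lies in $W^{2,4}_{\rm loc}$, hence it is smooth. It tends to $e_1$ at infinity, because $\varphi$ is Lipschitz and belongs to $L^6$.

\emph{Step 3: topology and energy.}
On each unit normal disc, $V$ is $C^1$-close to a rotation of $U_0$, and $U_0$ is an orientation preserving diffeomorphism of the disc onto a polar cap. Outside these discs $V$ stays away from the poles. Hence every point near $\pm e_3$ is a regular value of $V$. Its preimage is a graph over $\Gamma_\pm$ with bounded height and slope, oriented by increasing $t$. Since $\Phi$ is isotopic to the identity and $\gamma^h$ is close to $\gamma^0$, this proves the assertions about $\{u_3=\pm1\}$ and $H(u)$.

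Lemma~\ref{lem-B} gives $E(U)=\pi\Lambda|\Gamma|+O(R\log\Lambda)$, and \eqref{Epull} gives $|E(u)-E(U)|\lp R^{1/2}\|z\|_X\lp1$. We conclude with $|\Gamma|\sim2\pi nR$, $R=\Lambda/(2c)$ and $\Lambda\sim|\log c|$.
\end{proof}

\section{Balanced braids}\label{sec-ode}

In this section we prove Proposition~\ref{prop-braid}. The notation is independent of that of Sections~\ref{sec-BS}--\ref{sec-red}, and constants are independent of the large integer $k$.

\subsection{Two ropes}

We use two types of rope. Both have $m$ strands at the points $q_j=e^{2\pi ij/m}$, $j\in\Z/m$, with signs $\epsilon_j=1$.
\begin{itemize}
\item Type I: $m=2$.
\item Type II: $m=5$, with a sixth strand at $q_*=0$ that has sign $\epsilon_*=-1$.
\end{itemize}
Let $M$ be the number of strands and $\epsilon=\sum\epsilon_j$. Put
\[
I_j(z)=\sum_{l\neq j}\frac{\epsilon_j\epsilon_l}{\bar z_j-\bar z_l}.
\]
Then $I(q)=\lambda q$, with $\lambda=1/2$ for type I and $\lambda=1$ for type II.

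The map $\mathbf B=\lambda^{-1}DI(q)$ is antilinear on $\mathcal V=\{\sum z_j=0\}$. For type I, this space is spanned by $v_1=q$. For type II, it has the basis $v_a=(q_j^a)_j$, $1\leq a\leq4$, together with $v_0=(1,1,1,1,1,-5)$. The sum of $(1-\zeta^a)/(1-\zeta)^2$ over the fifth roots of unity $\zeta\neq1$ equals $2,0,-1,-1$ for $a=1,2,3,4$. It follows that $\mathbf Bv_1=-v_1$ for both types, and that for type II
\begin{equation}\label{Bv}
\mathbf Bv_2=v_0,\qquad\mathbf Bv_0=6v_2,\qquad\mathbf Bv_3=2v_4,\qquad\mathbf Bv_4=2v_3 .
\end{equation}

We take two ropes of the same type. The first has strands $D/2+z_j$ and signs $\epsilon_j$. The second has strands $-D/2+\tilde z_j$ and signs $-\epsilon_j$. Here $z,\tilde z\in\mathcal V$. The permutation $\sigma$ is $j\mapsto j+k$ on the first rope and $j\mapsto j+\tilde k$ on the second, where $\tilde k=Q-k$. The involution $\iota$ is $j\mapsto-j$. Both fix the cores. With
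\[
F_j=-\sum_l\epsilon_j\epsilon_l\big/\,\overline{D+z_j-\tilde z_l},
\]
system \eqref{K} becomes
\begin{gather}
D''+\Re D+\frac2M\sum_jF_j=0,\label{eqD}\\
z_j''+\Re z_j+I_j(z)+F_j-\frac1M\sum_lF_l=0,\label{eqz}
\end{gather}
together with \eqref{eqz} for $(-D,\tilde z,z)$ in place of $(D,z,\tilde z)$.

The mean $C$ of all strands has been set to zero. In general it decouples and satisfies $C''+\Re C=0$, whose symmetric periodic solutions are the multiples of $\cos t$. It therefore suffices to find a symmetric solution of \eqref{eqD}--\eqref{eqz} at which the linearization is injective on symmetric functions.

Put $\omega=k/m$, $\ell=\lambda^{1/2}/|\omega|$ and $D_0=(2\epsilon^2/M)^{1/2}$. We write
\begin{equation}\label{rope}
D=D_0+w,\qquad z=\ell e^{i\varphi}(q+Z+\eta),\qquad\varphi=\omega t+\psi,
\end{equation}
where $\psi$ is real and $\eta\in\mathcal V$ has a real $v_1$-coordinate. The term $Z$ is the deformation of the rope by the nearly uniform field of the other one. It is zero for type I, and for type II it is
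\[
Z=\ell\Big(\frac89\,\frac{e^{-i\varphi}}{\bar D}\,v_0+\frac43\,\frac{e^{i\varphi}}D\,v_2\Big).
\]
The periodicity and symmetry conditions say that $w$ and $\psi$ are $2\pi$-periodic, that $\psi$ is odd, and that
\[
w(-t)=\overline{w(t)},\qquad\eta_j(t+2\pi)=e^{-2\pi i\omega}\eta_{\sigma(j)}(t),\qquad\eta_{\iota(j)}(-t)=\overline{\eta_j(t)} .
\]
The second rope is written in the same way, with $\tilde k$ and $-D$. At each $t$, \eqref{rope} is a local change of coordinates.

Let $\|f\|_A=\sum_\nu|\hat f(\nu)|$, where $\nu\in m^{-1}\Z$. This is an algebra norm. For $x=(w,\psi,\eta,\tilde\psi,\tilde\eta)$ put
\[
\|x\|=\|w\|_A+\|w''\|_A+\sum_{\text{two ropes}}\big(\|\psi'\|_A+k^{-1}\|\psi''\|_A+k\|\eta\|_A+k^{-1}\|\eta''\|_A\big).
\]
This norm also controls $\|\psi\|_A$ and $\|\eta'\|_A$.

Divide \eqref{eqz} by $\ell e^{i\varphi}$. With $Y=q+Z+\eta$ we obtain
\begin{equation}\label{eqY}
(\partial_t+i\varphi')^2Y+\omega^2\lambda^{-1}I(Y)+\tfrac12Y+\tfrac12e^{-2i\varphi}\bar Y+\ell^{-1}e^{-i\varphi}\Big(F-\frac1M\sum_lF_l\Big)=0 .
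\end{equation}
Let $L=(\partial_t+i\omega)^2+\omega^2\mathbf B$. We write the whole system as $\mathbf Lx+\NN(x)=0$, where
\[
\mathbf Lx=\big(w''+\Re w+\bar w,\ L(\eta+i\psi q),\ \tilde L(\tilde\eta+i\tilde\psi q)\big).
\]
In the next lemma, $O(1/k)$ refers to the $C^2$ norm of a map from a fixed small ball for $\|\cdot\|$ into $A$.

\begin{lemma}\label{lem-N}
The first component of $\NN$ is $O(w^2)+O(1/k)$. The second is
\[
\NN_0(w)+\NN_*+\sum_{p=\pm1,\pm2}e^{ip\omega t}\NN_p+O(1/k).
\]
Here $\NN_0$ is analytic in $w$, and $\NN_*$, $\NN_p$ are analytic in $(w,w',\psi,\psi',\psi''/k,k\eta,\eta')$. These real analytic functions do not depend on $t$ and are bounded uniformly in $k$, and $\NN_*$ vanishes to second order at the origin. The third component has the same form.
\end{lemma}

\begin{proof}
Since $\sum\epsilon_lq_l=0$, we have $F_j=-\epsilon\epsilon_j/\bar D+\epsilon\epsilon_j\bar z_j/\bar D^2+O(k^{-2})$. This gives the first assertion.

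In \eqref{eqY} the terms of size $k^2$ cancel because $I(q)=\lambda q$. Moreover,
\begin{align*}
(\partial_t+i\varphi')^2(q+\eta)+\omega^2(q+\mathbf B\eta)&=L(\eta+i\psi q)-\psi'^2q+2i\psi'\eta'+(i\psi''-2\omega\psi'-\psi'^2)\eta,\\
(\partial_t+i\varphi')^2(e^{-i\varphi}/\bar D)&=e^{-i\varphi}(1/\bar D)'',\\
(\partial_t+i\varphi')^2(e^{i\varphi}/D)&=e^{i\varphi}\big[(-4\varphi'^2+2i\psi'')/D+4i\varphi'(1/D)'+(1/D)''\big].
\end{align*}
For type I no term of size $k$ is left. For type II we have $(\epsilon_j-\epsilon/M)_j=v_0/3$ and $\ell^{-1}=\omega^2\ell$. The terms of size $k$ are then
\[
\omega^2\ell\Big[\frac{e^{i\varphi}}D\Big(\frac89\mathbf Bv_0-\frac{16}3v_2\Big)+\frac{e^{-i\varphi}}{\bar D}\Big(\frac43\mathbf Bv_2-\frac43v_0\Big)\Big],
\]
and they vanish by \eqref{Bv}.

Up to $O(1/k)$, the remaining terms are the following.
\begin{itemize}
\item The terms at least quadratic in $(\psi,\eta)$ in the first identity, and the part of $\omega^2\lambda^{-1}I(Y)$ quadratic in $\eta$. They form $\NN_*$.
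\item The other derivatives of $Z$, and the part of $\omega^2\lambda^{-1}I(Y)$ bilinear in $(Z,\eta)$. They carry a factor $e^{\pm i\varphi}$.
\item The part of $\omega^2\lambda^{-1}I(Y)$ quadratic in $Z$, and $\frac12q_j+e^{-2i\varphi}(\frac12+\epsilon\epsilon_j/\bar D^2)\bar q_j$. They are functions of $w$ multiplied by $1$ or $e^{\pm2i\varphi}$.\qedhere
\end{itemize}
\end{proof}

\subsection{Existence and nondegeneracy}

The operator $w''+\Re w+\bar w$ acts as $\partial_t^2+2$ on $\Re w$ and as $\partial_t^2-1$ on $\Im w$. It is invertible on $2\pi$-periodic functions.

By \eqref{Bv}, the symbol of $L$ at the frequency $\nu=\omega s$ splits into blocks
\[
\omega^2\begin{pmatrix}-(s+1)^2&b_1\\ b_2&-(s-1)^2\end{pmatrix},\qquad b_1b_2\in\{1,4,6\}.
\]
They correspond to the pairs $(v_1,v_1)$, $(v_3,v_4)$ and $(v_0,v_2)$, and each acts on one coordinate and the conjugate of the other. The determinants are $\omega^4((s^2-1)^2-b_1b_2)$. Their real zeros form the set
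\[
\Sigma=\Big\{0,\ \pm\sqrt2,\ \pm\sqrt3,\ \pm\sqrt{1+\sqrt6}\Big\}.
\]
The nonzero zeros are simple and irrational. No two elements of $\Sigma$ differ by $1$ or $2$.

We choose $k$ so that $ks$ and $\tilde ks$ are at distance at least $1/20$ from $\Z$ for all $s\in\Sigma\setminus\{0\}$. By equidistribution, each of these six conditions fails on a set of density $1/10$. So infinitely many $k$ satisfy all of them.

The zero $s=0$ occurs only in the first block. On the real and imaginary parts of the $v_1$-coordinate, that block is
\[
\begin{pmatrix}-\nu^2-2\omega^2&-2i\omega\nu\\ 2i\omega\nu&-\nu^2\end{pmatrix},\qquad\text{with determinant }\nu^2(\nu^2-2\omega^2).
\]
The imaginary part is odd, so it has no mode $\nu=0$. For $0<|\nu|\leq|\omega|$, a unit forcing gives a real part $O(1/(k|\nu|))$ and an imaginary part $O(1/\nu^2)$. Near a simple zero the inverse of a block is $O(1/(k\operatorname{dist}(\nu,\omega\Sigma)))$. Away from the zeros it is $O(1/(k^2+\nu^2))$. Therefore, as a map from $A$ to the norm $\|\cdot\|$, the operator $L^{-1}$ multiplies the frequency $\nu$ by $O(\mathfrak g(\nu))$, where
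\begin{equation}\label{gain}
\mathfrak g(\nu)=\frac1{1+\operatorname{dist}(\nu,\omega\Sigma)}+\frac1k\quad(\nu\neq0),\qquad\mathfrak g(0)=\frac1k .
\end{equation}
In particular $\mathbf L^{-1}$ is bounded uniformly in $k$. Lemma~\ref{lem-N} and \eqref{gain} give $\|\mathbf L^{-1}\NN(0)\|\lesssim1/k$.

Consider the bounded operator $\mathbf T=\mathbf L^{-1}D\NN(0)$. Up to $O(1/k)$, its $w$-component is zero and it does not couple the two ropes. On the variables of one rope it is, up to $O(1/k)$, a sum of operators that shift frequencies by $p\omega$, $p=\pm1,\pm2$, followed by $L^{-1}$. Since $\Sigma\cap(\Sigma+p)=\emptyset$, we have $\mathfrak g(\nu)\mathfrak g(\nu+p\omega)\lesssim1/k$. So the square of this block is $O(1/k)$, and hence $\|\mathbf T^3\|\lesssim1/k$. Thus $1+\mathbf T$ has a uniformly bounded inverse.

As $\NN$ is bounded in $C^2$, the contraction principle applied to
\[
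x=-(1+\mathbf T)^{-1}\mathbf L^{-1}\big(\NN(x)-D\NN(0)x\big)
\]
gives a solution with
\begin{equation}\label{xsmall}
\|x\|\lesssim1/k,
\end{equation}
at which $\mathbf L+D\NN(x)$ is invertible. This is a nondegenerate balanced braid.

\begin{proof}[Proof of Proposition~\ref{prop-braid}]
(i) Take ropes of type II. They lie in the half-planes $\pm\Re\gamma>0$, so they are not linked with each other. By \eqref{rope} and \eqref{xsmall}, the five outer strands of the first rope wind $5\omega=k$ times in total around its core. Those of the second wind $Q-k$ times. Hence $\Lk=Q$.

(ii) Take ropes of type I with $Q=1$. Then $D_0=2$, $2\omega=k$, $2\tilde\omega=1-k$ and $\ell^2=2/k^2$. Write $z=(a,-a)$ and $\tilde z=(b,-b)$, so that $a=\ell e^{i\varphi}(1+\eta)$ with $\eta$ a real scalar. We have
\[
\mathcal T_1=2\int_0^{2\pi}\Re D\,dt=8\pi+O(1/k),\qquad\mathcal T_2=2\int_0^{2\pi}\Im w\,\sin t\,dt .
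\]
All error terms below are measured in $A$.

The difference $F_0-F_1$ is odd in $a$. By \eqref{eqY} and \eqref{xsmall}, the second component of $\NN(x)$ is therefore
\[
\big(\tfrac12+e^{-ikt}+e^{-ikt}g\big)q+O(k^{-2}),\qquad g=e^{-2i\psi}\big(\tfrac12+2/\bar D^2\big)-1,
\]
and $\|g\|_A+\|g'\|_A\lesssim1/k$. The frequencies of $g$ below $k/100$ gain a factor $1/k$ in \eqref{gain}, and the others have total size $O(k^{-2})$. So, up to $O(k^{-2})$ in the norm $\|\cdot\|$, the pair $(\psi,\eta)$ contains only the frequencies $0,\pm k$. It follows that
\[
a^2=\ell^2e^{ikt}(1+g_0+g_1),\qquad\|g_0\|_A+\|g_1\|_A+\|g_1'\|_A\lesssim k^{-2},
\]
where $g_0$ contains only the frequencies $0,\pm k$. In particular, the Fourier coefficients of $a^2$ at $\pm1$ are $O(k^{-5})$. The same holds for $b^2$, with $1-k$ in place of $k$.

Equation \eqref{eqD} reads
\[
D''+\Re D=\overline{\frac4D+\frac{4(a^2+b^2)}{D^3}+\frac{4(a^4+6a^2b^2+b^4)}{D^5}}+O(k^{-6}).
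\]
It first gives $w=O(k^{-2})$. Since $a^2+b^2=\ell^2e^{ikt}+\tilde\ell^2e^{i(1-k)t}+O(k^{-4})$, it then gives $w=O(k^{-4})$. Consequently
\[
\Im w''-\Im w=-\Im\Big(\frac{a^2+b^2}2+\frac{a^4+b^4}8+\frac34a^2b^2\Big)+O(k^{-6}).
\]
Multiply by $\sin t$ and integrate. The first two terms on the right contribute $O(k^{-5})$, while $a^2b^2=\ell^2\tilde\ell^2e^{it}+O(k^{-6})$. We find
\[
\mathcal T_2=\frac{3\pi}4\ell^2\tilde\ell^2+O(k^{-5})=\frac{3\pi}{k^4}+O(k^{-5}),
\]
which is nonzero for large $k$.
\end{proof}

\section{The dipole at infinity}\label{sec-far}

\begin{proof}[Proof of Theorem~\ref{thm-far}]
Let $u$ be the wave constructed in Section~\ref{sec-red} from the braid of Proposition~\ref{prop-braid}(ii). We compute $\int G$.

Let $\mathfrak a$ be the differential of the longitude on $\S^2$, multiplied by a cutoff that vanishes near the poles and equals $1$ outside two small polar caps. The form $d\mathfrak a$ has integral $2\pi$ over the north cap and $-2\pi$ over the south cap. The field $\tilde G=u^*\mathfrak a-\nabla\theta_u$ has compact support, and
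\[
|G-\tilde G|\lesssim u_3^2|\nabla u|\lesssim e(u).
\]
Since $E(u)\lp R$, the coarea formula gives
\[
\int G=\frac12\int x\times\curl\tilde G+O_*(R)=\frac12\int_{\S^2}\Big(\int_{u^{-1}(P)}x\times dx\Big)d\mathfrak a(P)+O_*(R).
\]
By Step 3 of Section~\ref{sec-red}, for $P$ in the caps the curve $u^{-1}(P)$ is the image under $\Phi$ of a graph over $\Gamma_\pm$ with bounded height and slope. Also $\|\xi\|_\infty\lesssim\|\zeta'\|\leq R^{1/2}|\zeta|_*\lp1$. Hence
\[
\int G=\pi\sum_jd_j\int_0^{2\pi}X_j\times X_j'\,dt+O_*(R).
\]
By \eqref{X},
\[
R^{-2}X_j\times X_j'=-(1+2\delta\Re\gamma_j)\,e_1+\delta\big(\Im\gamma_j\,e_r+\Im\gamma_j'\,e_t\big)+O(\delta^2).
\]
We sum over $j$, integrate the last term by parts, and use $\sum d_j=0$ and $\gamma\to\gamma^0$. This gives
\[
\int G_1=-2\pi R^2\delta\,(\mathcal T_1+o(1)),\qquad\int G_2=2\pi R^2\delta\,(\mathcal T_2+o(1)).
\]
Since $cE(u)\lp1$, formula \eqref{ab} shows that $\beta_2\neq0$ for small $c$, and that $\beta_2/\alpha\to-\mathcal T_2/\mathcal T_1\neq0$.
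\end{proof}

\appendix
\setcounter{section}{1}
\setcounter{equation}{0}
\setcounter{teo}{0}
\section*{Appendix}

We prove the form of the stability of the planar vortex used in Proposition~\ref{prop-coer}. The nondegeneracy of this vortex is also used in \cite{LW}. The argument follows the one for the Ginzburg--Landau vortex in \cite{Mi,dPFK}. Here $U_0$ is not truncated, and $D_\rho$ is the disc of radius $\rho$.

For a tangent field $\phi=a\,e_\Theta+b\,e_\theta$, set
\[
[\phi]_\rho^2=\|\phi\|_{H^1(D_2)}^2+\int_{D_\rho\setminus D_1}|\nabla a|^2+|\nabla b|^2+a^2 .
\]
This quantity controls $\int_{D_\rho}e^{-r/4}b^2$ uniformly in $\rho$. The fields $e_3\times U_0$, $\partial_1U_0$ and $\partial_2U_0$ are mutually orthogonal in $L^2(\chi_0\,dy)$. We write
\[
\phi=p_0\,e_3\times U_0+p\cdot\nabla U_0+\phi^\perp,
\]
with $\phi^\perp$ orthogonal to all three.

\begin{lemma}\label{lem-2D}
There is $C>0$ such that, for all large $\rho$ and all tangent $\phi\in H^1(D_\rho)$,
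\[
\int_{D_\rho}\qq_{U_0}(\phi)\geq C^{-1}[\phi^\perp]_\rho^2-C\rho^{-2}|p|^2-Ce^{-\rho/4}p_0^2 .
\]
\end{lemma}

\begin{proof}
A direct computation gives
\[
\qq_{U_0}(\phi)=|\nabla a|^2+|\nabla b|^2+\frac{2\cos\Theta}{r^2}(a\,\partial_\vartheta b-b\,\partial_\vartheta a)+V_1a^2+V_2b^2,
\]
with $V_1=(r^{-2}-1)\cos2\Theta$ and $V_2=(r^{-2}-1)\cos^2\Theta-\Theta'^2$.

\emph{The whole plane.}
The form is continuous for $[\cdot]_\infty$, and smooth fields with compact support in $\R^2\setminus\{0\}$ are dense. We decompose such fields in Fourier modes.

On the radial mode we use
\[
(-\Delta+V_1)(r\Theta')=\sin2\Theta>0,\qquad(-\Delta+V_2)\sin\Theta=0,
\]
which follow from \eqref{profile}. The form on this mode is a positive multiple of
\[
\int\Big[(r\Theta')^2\Big|\Big(\frac a{r\Theta'}\Big)'\Big|^2+\frac{\sin2\Theta}{r\Theta'}\,a^2+\sin^2\Theta\,\Big|\Big(\frac b{\sin\Theta}\Big)'\Big|^2\Big]r\,dr .
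\]
On a mode $(a(r)\cos l\vartheta,-b(r)\sin l\vartheta)$ with $l\geq1$, and on its rotations, it is a positive multiple of
\[
Q_l=\int\Big[a'^2+b'^2+V_1a^2+V_2b^2+\frac{l^2(a^2+b^2)-4l\,ab\cos\Theta}{r^2}\Big]r\,dr .
\]
The field $\partial_1U_0$ gives the positive solution $(a_*,b_*)=(\Theta',\sin\Theta/r)$ of the Euler--Lagrange system of $Q_1$. Therefore
\[
Q_1=\int\Big[a_*^2\Big|\Big(\frac a{a_*}\Big)'\Big|^2+b_*^2\Big|\Big(\frac b{b_*}\Big)'\Big|^2+\frac{2a_*b_*\cos\Theta}{r^2}\Big(\frac a{a_*}-\frac b{b_*}\Big)^2\Big]r\,dr .
\]
For $l\geq2$ we have $Q_l\geq Q_1+(l-1)^2\int(a^2+b^2)\,dr/r$. By density and Fatou's lemma, the form is nonnegative on $\{[\phi]_\infty<\infty\}$, and it vanishes only on the span of the three fields.

\emph{Coercivity on $\phi^\perp$.}
Suppose that $\rho_i\to\infty$, $\phi_i=\phi_i^\perp$, $[\phi_i]_{\rho_i}=1$ and $\int_{D_{\rho_i}}\qq_{U_0}(\phi_i)\leq o(1)$. The form is the sum of the principal part
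\[
\int_{D_2}|\nabla\phi|^2+|\phi|^2+\int_{D_\rho\setminus D_2}|\nabla a|^2+|\nabla b|^2+a^2,
\]
which is equivalent to $[\phi]_\rho^2$, and of lower order terms. The lower order terms are weakly continuous on bounded sets and uniformly small outside large discs. So a weak limit $\phi$ satisfies $\int\qq_{U_0}(\phi)\leq0$ and the orthogonality conditions, whence $\phi=0$. The lower order terms then tend to zero, and so does the principal part. This contradicts $[\phi_i]_{\rho_i}=1$.

\emph{The cross terms.}
Each of the three fields $Z$ solves the linearized equation. Its pairing with a tangent field $\phi$ under the form is therefore $\int_{\partial D_\rho}\partial_rZ\cdot\phi$. For $Z=e_3\times U_0$, the derivative $\partial_rZ$ is $O(e^{-\rho})$. For $Z=\partial_1U_0$, the pairing is $\rho^{-1}\int_0^{2\pi}b(\rho,\vartheta)\sin\vartheta\,d\vartheta$ up to exponentially small terms. As $\sin\vartheta$ has mean zero, the trace inequality on $D_\rho\setminus D_{\rho/2}$ bounds this by $C\rho^{-1}[\phi]_\rho$. The same holds for $\partial_2U_0$, and the pairings of the translation modes with each other are $O(\rho^{-2})$. Young's inequality completes the proof.
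\end{proof}

\end{document}
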